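\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[left=2.7cm,right=2.7cm,top=3.5cm,bottom=3cm]{geometry}
\usepackage{amsthm,amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
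\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Av}{Av}

\begin{document}

\title[A class number formula for Heegner divisors]
{A class number formula for Heegner divisors\\ via Selberg zeta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11G18, 11G40, 11F37, 11F72, 14G40}

\begin{abstract}
This article proves an integral refinement of the Gross--Kohnen--Zagier theorem in prime level $p$. Up to powers of $2$, $3$ and $p$, the analytic order of the Shafarevich--Tate group of the Jacobian of $X_0^+(p)$ is the square of the index of the lattice spanned by all Heegner divisors, provided that the analytic rank equals the genus. A parallel formula in rank zero involves the index of the lattice of definite ternary theta series. Both follow from an identity between the Petersson determinant of the integral cusp forms of weight $3/2$ and the real period of $J_0(p)$, which is obtained by comparing two Selberg zeta functions.
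\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p\geq 5$ be a prime, let $X=X_0(p)$, and let $J$ be its Jacobian, of dimension $g$. The Fricke involution $w$ splits $J$, up to an isogeny of $2$-power degree, into the Jacobian $J^+$ of $X^+=X/w$ and the abelian variety $J^-=(1-w)J$. The newforms attached to $J^+$ have sign $-1$ in their functional equation, and those attached to $J^-$ have sign $+1$. Put $g^+=\dim J^+$ and
\[
R=\Z[1/6p].
\]
For real numbers $a$ and $b$, write $a\sim b$ if $a=ub$ with $u\in R^\times$. The real period $\Omega(A)$ of an abelian variety $A$ over $\Q$ is the volume of $A(\R)$ for a N\'eron differential of top degree.

Each negative discriminant $-D$ that is a square modulo $4p$ gives rise to a \emph{Heegner divisor} on $X^+$. It is the sum of the roots of the quadratic forms $[pa,b,c]$ of discriminant $-D$, taken modulo $\Gamma_0(p)$ and $w$ and weighted by the inverse orders of their stabilizers. Subtracting a multiple of the cusp yields a class $y_D\in J^+(\Q)\otimes R$. Let
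\[
\cH\subseteq J^+(\Q)\otimes R
\]
be the $R$-module spanned by all the $y_D$. The Gross--Kohnen--Zagier theorem states that these classes are the coefficients of a modular form of weight $3/2$, and it implies that $\cH$ has rank at most $g^+$. Let $\Reg(\cH)$ be the determinant of the N\'eron--Tate pairing on a basis of $\cH$ modulo torsion if the rank is $g^+$, and $0$ otherwise.

The modularity of the $y_D$ goes back to \cite{GKZ} and was generalized in \cite{Bo2} and \cite{YZZ}. Beneish, Darmon, Gehrmann and Roset \cite{BDGR} derived its analogue for Shimura curves from $p$-adic families of definite ternary theta series. These results describe the relative positions of the Heegner divisors in a rational vector space. They leave open how large $\cH$ is inside the Mordell--Weil group. The goal of this article is to answer this question in terms of $L$-values.

\begin{theorem}\label{thm:heegner}
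We have
\[
\frac{1}{g^+!}\,L^{(g^+)}(J^+,1)\ \sim\ \Omega(J^+)\cdot\Reg(\cH).
\]
\end{theorem}

This is an analogue of the formula that expresses the leading term of the zeta function of a real cyclotomic field as the regulator of the cyclotomic units. Unlike in the Gross--Zagier formula, no auxiliary quadratic twist appears.

For $J^-$, ternary theta series take the place of Heegner divisors. Let $S$ be the module of cusp forms of weight $3/2$ and level $\Gamma_0(4p)$ in Kohnen's plus space whose coefficients lie in $R$. It is free of rank $g$, and the Shimura correspondence splits it as $S^+\oplus S^-$, in accordance with $J^+$ and $J^-$. Each supersingular elliptic curve $E_i$ over $\overline{\F}_p$ has a theta series $\vartheta_i$, attached to the elements of trace zero in $\Z+2\,\mathrm{End}(E_i)$. The combinations $\sum a_i\vartheta_i$ with $a_i\in R$ and $\sum a_i=0$ form a submodule $\Theta$ of $S^-$. Its index is taken to be $0$ if it is not finite.

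\begin{theorem}\label{thm:theta}
We have
\[
L(J^-,1)\ \sim\ \Omega(J^-)\cdot\frac{[S^-:\Theta]^2}{p-1}.
\]
\end{theorem}

Let $\#\Sha_{\rm an}$ denote the order of the Shafarevich--Tate group predicted by the conjecture of Birch and Swinnerton-Dyer. By \cite{Ma}, the torsion subgroup of $J(\Q)$ and the component group of $J$ at $p$ are both generated by the cuspidal class. This class has order the numerator of $(p-1)/12$, and $w$ acts on it by $-1$. By \cite{KL}, the group $J^+(\Q)$ has rank $g^+$ when $L^{(g^+)}(J^+,1)\neq0$. The two theorems therefore give the following.

\begin{corollary}\label{cor:sha}
If $L^{(g^+)}(J^+,1)\neq 0$, then $\#\Sha_{\rm an}(J^+)\sim[J^+(\Q)\otimes R:\cH]^2$. If $L(J^-,1)\neq0$, then $\#\Sha_{\rm an}(J^-)\sim[S^-:\Theta]^2$.
\end{corollary}

In particular, these analytic orders are squares of integers up to units of $R$. No hypothesis is made on the residual Galois representations, so Eisenstein primes, supersingular primes and congruence primes are all covered. The proof also gives a statement for a single elliptic curve.

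\begin{corollary}\label{cor:curve}
Let $E$ be an optimal elliptic curve of conductor $p$ and analytic rank one, and let $\cH_E\subseteq E(\Q)\otimes R$ be the image of $\cH$. For every prime $\ell$ dividing neither $6p$ nor the modular degree of $E$,
\[
\ord_\ell\#\Sha_{\rm an}(E)=2\ord_\ell\,[E(\Q)\otimes R:\cH_E].
\]
\end{corollary}

Our approach rests on a formula for the size of the lattice $S$. For a submodule $S'\subseteq S$ with basis $(g_i)$, put
\[
V(S')=\det\big(\pi\langle g_i,g_j\rangle\big),\qquad
\langle g_1,g_2\rangle=\frac16\int_{\Gamma_0(4p)\backslash\mathfrak H}g_1\overline{g_2}\,y^{3/2}\,\frac{dx\,dy}{y^2}.
\]

\begin{theorem}\label{thm:period}
We have $V(S^+)\sim\Omega(J^+)$ and $V(S^-)\sim\Omega(J^-)$.
\end{theorem}

The Petersson norm of an eigenform of half-integral weight is known to be an algebraic multiple of a period of its Shimura lift \cite{Sh,KZ,Ko2}. Prasanna \cite{Pr1,Pr2} studied the integrality of this relation, and its link with the existence of quadratic twists whose central $L$-value is an $\ell$-adic unit. For a fixed form, Ono and Skinner \cite{OS} produced such twists for all but finitely many $\ell$.

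One divisibility in Theorem~\ref{thm:period} follows from Kohnen's formula for products of Fourier coefficients. As in Iwasawa theory, we turn this divisibility into an equality by means of an analytic formula for the product over all eigenforms. That formula comes from the non-holomorphic part of the spectrum. The arithmetic Riemann--Roch theorem relates $V(S)$ to the determinant of the Laplacian in weight $3/2$. Together with the Cheeger--M\"uller theorem, it also relates $\Omega(J)$ to the determinant of the Laplacian on even functions. The two determinants agree up to local terms because of an identity
\[
Z_\rho(s)=Z_e(2s-\tfrac12)
\]
between Selberg zeta functions, which reflects the Shimura correspondence for Maass forms \cite{KS}. The local terms never have to be evaluated. They depend on $p$ through four parameters, and are fixed by the curves $X_0(p)$ of genus at most one.

The idea of comparing analytic torsion across a functorial transfer was used for the Jacquet--Langlands correspondence by Freixas i Montplet \cite{Fr} and by Calegari and Venkatesh \cite{CV}. Our comparison of hyperbolic terms is modeled on the comparison of elliptic terms in \cite{Ko1,SZ}. The passage from cusps to smooth metrics follows the gluing method of \cite{BFK}, and is close in spirit to \cite{Fi}.

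\begin{remark}
The article does not treat the primes $2$, $3$ and $p$, composite levels, or Shimura curves. It also does not prove that the indices above compute the actual Shafarevich--Tate groups. Corollary~\ref{cor:sha} shows that, away from $6p$, this is equivalent to the Birch and Swinnerton-Dyer formula.
\end{remark}

The article is organized as follows. Section~\ref{sec:reduction} deduces Theorems~\ref{thm:heegner} and~\ref{thm:theta} from Theorem~\ref{thm:period}, and proves the easier divisibility. Section~\ref{sec:half} uses Borcherds products to show that the cohomology of the sheaf of cusp forms of weight $3/2$ has no torsion. Section~\ref{sec:selberg} proves the identity of zeta functions. Section~\ref{sec:det} turns it into an identity between determinants for smooth metrics, and these determinants are evaluated in Section~\ref{sec:RR}. Finally, Section~\ref{sec:small} treats the small levels, completes the proofs, and checks the result for $p=37$.

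\section{Heegner divisors, theta series and periods}\label{sec:reduction}

This section expresses the regulator of $\cH$ and the index of $\Theta$ in terms of $V(S^\pm)$, and shows that $V(S^\pm)$ divides $\Omega(J^\pm)$.

\subsection{Three classical formulas}
Let $\T$ be the Hecke algebra of $S_2(\Gamma_0(p))$ over $R$. By \cite{Ko1}, it acts on $S$ through the operators of square index, and $S\otimes\R$ has an orthogonal basis of eigenforms $g_f=\sum c_f(n)q^n$ indexed by the newforms $f$ of level $p$. The modules $S^\pm$ are the eigenspaces of $w=-U_p$. Put $\langle f,f\rangle=\int_{\Gamma_0(p)\backslash\mathfrak H}|f|^2\,dx\,dy$ and $\omega_f=2\pi if(\tau)\,d\tau$. Let $c_n\in S^\vee=\mathrm{Hom}_R(S,R)$ be the $n$-th Fourier coefficient. The $c_n$ generate $S^\vee$ over $R$. By the formulas for the Hecke operators, those with $-n$ a fundamental discriminant generate it over $\T$.

We use the following results. In each of them $\doteq$ denotes equality up to a sign and a power of $2$ that do not depend on $f$.

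\begin{enumerate}
\item (Kohnen \cite[Theorem 3 and Corollary 1]{Ko2}.) Let $-m$ and $-n$ be negative discriminants, with $-n$ fundamental. There is a class $Z_{m,n}\in H_1(X(\C),\{\text{cusps}\};\Z)$, a sum of geodesics weighted by a genus character, such that for every $f$
\begin{equation}\label{eq:kohnen}
\frac{c_f(m)c_f(n)}{\langle g_f,g_f\rangle}\doteq\frac{1}{\pi i\langle f,f\rangle}\int_{Z_{m,n}}\omega_f .
\end{equation}
If $m=n$ and $(\frac{-n}{p})$ is the eigenvalue of $w$ on $f$, both sides are $\doteq\sqrt n\,L(f,\chi_{-n},1)/\pi\langle f,f\rangle$.

\item (Gross--Kohnen--Zagier \cite[Theorem C]{GKZ}; see \cite{Bo2} for modularity with arbitrary $D$.) If $wf=f$, there is an element $y_f$ of the $f$-component of $J^+(\Q)\otimes\R$ such that
\begin{equation}\label{eq:gkz}
(y_D)_f\doteq c_f(D)\,y_f\quad\text{for all }D,\qquad
\langle y_f,y_f\rangle\doteq\frac{L'(f,1)}{\pi\langle g_f,g_f\rangle}.
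\end{equation}
Here Jacobi cusp forms of weight $2$ and index $p$ are identified with $S^+\otimes\C$ as in \cite[Theorem 5.6]{EZ}. The coefficient $c_D$ vanishes on $S^+$ unless $-D$ is a square modulo $4p$.

\item (Gross \cite[\S\S12--13]{Gr}.) Let $P$ be the module of divisors of degree zero on the supersingular curves $E_i$, with coefficients in $R$ and with the pairing $\langle E_i,E_j\rangle=\frac12\#\mathrm{Isom}(E_i,E_j)$. The map $\vartheta\colon P\to S$ induced by $E_i\mapsto\vartheta_i$ is $\T$-linear and vanishes on $P^+$. Let $e_f$ be an eigenvector with $wf=-f$, and let $-n$ be fundamental with $(\frac{-n}p)=-1$. Then
\begin{equation}\label{eq:gross}
L(f,1)L(f,\chi_{-n},1)\doteq\frac{\pi^2\langle f,f\rangle}{\sqrt n}\cdot\frac{c_n(\vartheta(e_f))^2}{\langle e_f,e_f\rangle}.
\end{equation}
\end{enumerate}

\begin{proposition}\label{prop:reduction}
We have
\[
\frac{1}{g^+!}L^{(g^+)}(J^+,1)\sim V(S^+)\Reg(\cH),\qquad
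(p-1)\,L(J^-,1)\sim V(S^-)\,[S^-:\Theta]^2 .
\]
In particular, Theorem~\ref{thm:period} implies Theorems~\ref{thm:heegner} and~\ref{thm:theta}.
\end{proposition}

\begin{proof}
By \eqref{eq:gkz}, the module $\cH$ modulo torsion is the image of $(S^+)^\vee$ under $x\mapsto\sum_fx(g_f)y_f$. The pullback of the height pairing to $(S^+)^\vee$ has determinant $\sim\prod_fL'(f,1)/V(S^+)$. This proves the first formula.

For the second, let $wf=-f$. By Waldspurger's theorem \cite{Wa} there is an $n$ as in \eqref{eq:gross} with $L(f,\chi_{-n},1)\neq0$. Comparing \eqref{eq:gross} with Kohnen's formula gives
\[
\pi\langle\vartheta(e_f),\vartheta(e_f)\rangle\doteq L(f,1)\langle e_f,e_f\rangle .
\]
Taking determinants on $P^-$ yields $V(S^-)[S^-:\Theta]^2\sim L(J^-,1)\,\mathrm{disc}(P^-)$. The mass formula gives $\mathrm{disc}(P)\sim p-1$. The module $P^+$ is spanned by the differences of Frobenius conjugate curves, so $\mathrm{disc}(P^+)\sim1$.
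\end{proof}

\subsection{One divisibility}
Complex conjugation on $X(\C)$ is induced by $\iota(\tau)=-\bar\tau$. Denote by $H^e$ and $H^o$ the even and odd parts of $H_1(X(\C),R)$.

\begin{proposition}\label{prop:divisibility}
The two quotients $\Omega(J^\pm)/V(S^\pm)$ belong to $R$.
\end{proposition}

\begin{proof}
For $\gamma\in H^e$, define a bilinear form on $S^\vee$ by
\[
B_\gamma(x,y)=\sum_f\Big(\int_\gamma\omega_f\Big)\frac{x(g_f)\,y(g_f)}{\pi\langle g_f,g_f\rangle}.
\]
The periods in \eqref{eq:kohnen} are purely imaginary, so $Z_{m,n}$ may be replaced by its odd part. This part lies in $H^o$, because $\iota$ fixes both cusps. By Riemann's bilinear relations, $B_\gamma(c_m,c_n)$ is $\doteq$ the intersection number of $\gamma$ with it, and so lies in $R$ when $-n$ is fundamental. Since $B_\gamma(x,ty)=B_{t\gamma}(x,y)$ for $t\in\T$, the form $B_\gamma$ is $R$-valued. Hence
\[
\det\big(B_\gamma\mid(S^\pm)^\vee\big)=V(S^\pm)^{-1}\prod_{wf=\pm f}\int_\gamma\omega_f\ \in R .
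\]
Fix a prime $\ell\nmid6p$. By \cite[II.15--16]{Ma}, the module $H^e\otimes\Z_{(\ell)}$ is free of rank one over $\T\otimes\Z_{(\ell)}$. Choose $\gamma$ to be a generator. Let $(t_i)$ be a basis of $\T^\pm$, and let $(\omega_j)$ be the dual basis of $H^0(X_R,\Omega^1)^\pm$. The product of periods above equals $\det(\int_{t_i\gamma}\omega_j)$, which is $\Omega(J^\pm)$ times a rational $\ell$-adic unit. So the quotient is rational and $\ell$-integral.
\end{proof}

It therefore suffices to prove that $V(S)\sim\Omega(J)$.

\section{Forms of weight $1/2$ in positive characteristic}\label{sec:half}

The Riemann--Roch theorem computes the determinant of the whole cohomology of a sheaf. In this section we realize $S$ as the $H^0$ of a vector bundle and determine its $H^1$.

\subsection{The sheaf of cusp forms}
Write $e(x)=e^{2\pi ix}$. The vector $\theta=(\theta_0,\theta_1)$, with $\theta_j=\sum_{n\equiv j\,(2)}q^{n^2/4}$, has weight $1/2$ for a unitary representation $\bar\rho$ of $\mathrm{Mp}_2(\Z)$. Let $\rho$ be the dual representation. Separating even from odd exponents and replacing $q$ by $q^{1/4}$ identifies the plus spaces of level $4p$ and weights $3/2$ and $1/2$ with the spaces of forms for $\Gamma_0(p)$ of types $\rho$ and $\bar\rho$. The Petersson product changes by a factor independent of $p$.

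Let $\phi_{-2}$ and $\phi_0$ be the vectors of theta coefficients of the two standard weak Jacobi forms of index one \cite[\S9]{EZ}. They have integer coefficients, and their determinant is $-12\eta^{-6}$. A form of weight $3/2$ and type $\rho$ can thus be written uniquely as $A\phi_{-2}+B\phi_0$, with $A$ and $B$ of weights $4$ and $2$. This defines a vector bundle on the open modular stack over $R$. Push it forward to the coarse curve, and extend it over the cusps by allowing only positive exponents. Since all stabilizers have order invertible in $R$, the result is a vector bundle $\cS$ of rank two on the smooth curve $X_R$, compatible with base change. By the $q$-expansion principle, $H^0(X_R,\cS)=S$.

Let $K$ be the canonical bundle of $X_R$. The pairing $(g_0h_0+g_1h_1)\,dq/q$ identifies $\cM=K\otimes\cS^\vee$ with the sheaf of forms of weight $1/2$ and type $\bar\rho$ that are holomorphic at the cusps.

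\subsection{Absence of torsion}
Fix a prime $\ell\nmid6p$. Let $h\in H^0(X_{\F_\ell},\cM)$ have the scalar expansion $\sum c(n)q^n$. The products in the next proof are variants of the twisted Borcherds products of \cite{BO}.

\begin{lemma}\label{lem:support}
Let $d\equiv1\bmod4$ be a positive square-free multiple of $p$. Then $c(dn^2)=0$ whenever $\ell\nmid dn$.
\end{lemma}

\begin{proof}
The open modular curve is affine, so $h$ lifts to a weakly holomorphic form $\tilde h=\sum\tilde c(n)q^n$ over $\Z_{(\ell)}$. Its polar parts at both cusps are divisible by $\ell$. The form $\tilde h|U_d=\sum\tilde c(dn)q^n$ lies in the plus space of level $4d$ and character $\chi=(\frac d\cdot)$.

Consider the lattice of binary forms $[da,2b,c]$ with the quadratic form $b^2-dac$. After a partial Fourier transform, its Weil representation is the tensor product of $\bar\rho$ with the permutation representation on $(\Z/d)^2$. Inducing $\tilde h|U_d$ from $\Gamma_1(d)$ gives a form $F$ for this Weil representation, whose partial Fourier transform is supported on primitive vectors. Since $\chi$ is primitive, we can normalize $F$, using a power of $\sqrt d$, so that its component at $[0,0,b/d]$ is $\chi(b)\,\tilde h|U_d$.

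These properties characterize $F$ and are preserved by Galois conjugation, so $F$ has rational coefficients by \cite{McG}. As $\ell\nmid d$, they are $\ell$-integral, and the polar part of $F$ is divisible by $\ell$. The group $\Gamma_0(d)$ acts on the lattice. It acts on the permutation representation by square scalars, and hence fixes $F$. Multiplying $\tilde h$ by an integer prime to $\ell$, we may assume that all coefficients of $F$ are multiples of $6$.

By \cite[Theorem 13.3]{Bo1} and \cite{Bo2}, the product
\[
\Psi=q^{a}\prod_{n\geq1}\ \prod_{b\bmod d}\big(1-e(b/d)q^n\big)^{\chi(b)\tilde c(dn^2)}
\]
is, for some $a\in\Q$, a meromorphic modular function on $\Gamma_0(d)$ with a character of finite order. Away from the cusps its divisor on $X_0(d)$ is $\ell Z$, for an integral divisor $Z$. The coefficients of $\Psi$ are integers of $k=\Q(\sqrt d)$. If $\sigma$ is the non-trivial automorphism of $k$, then $\Psi\cdot\sigma\Psi=q^{2a}$, which forces $a=0$. So the divisor of $\Psi$ is anti-invariant under $\sigma$. It does not involve the cusps, since they are rational.

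The class of $Z$ is a torsion point of $J_0(d)$ on which the Galois group acts through $\chi$. Since $J_0(d)$ is semistable, inertia at $p$ acts unipotently on its $\ell$-power torsion. As $\chi$ is ramified at $p$, the order $m$ of the class is prime to $\ell$. Therefore $\Psi^m=G^\ell$ for a rational function $G$ on $X_0(d)$ over $k$.

Let $O$ be a completion of the ring of integers of $k$ above $\ell$. The expansion of $G$ lies in the fraction field of the normal ring $O[[q]]$, and its $\ell$-th power is a unit of this ring. So it is itself a unit. It follows that
\[
q\frac{d}{dq}\log\Psi=-\sqrt d\sum_{n,j\geq1}n\,\tilde c(dn^2)\chi(j)q^{nj}\equiv0\bmod\ell .
\]
By induction on $n$, this gives $n\,c(dn^2)=0$ for all $n$.
\end{proof}

\begin{proposition}\label{prop:torsion}
The space $H^0(X_{\F_\ell},\cM)$ is spanned by $\theta$ for every $\ell\nmid6p$. Consequently $H^1(X_R,\cS)$ is free of rank one, and is dual to $R\theta$.
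\end{proposition}

\begin{proof}
We work over $\overline{\F}_\ell$ with vector-valued forms of level prime to $\ell$. Let $T$ be the translation by $1$, and let $A$ be the average of $T^{4j}$ over $j$ modulo $p$. The operation
\[
h\longmapsto h'=\big(A\,h(\tau/p)\big)(\tau/p)
\]
keeps the terms with $p\mid n$ and gives them the exponents $n/4p^2$. It sends $\theta$ to $\theta$, and $h'$ is a form of type $\bar\rho$ for $\Gamma^0(p)$.

The second component of $h'-Ah'$ involves the $c(n)$ with $n\equiv1\bmod4$ and $\ord_p(n)=1$. By Lemma~\ref{lem:support}, it is killed by $q\,d/dq$. So is its square, which has weight one and hence vanishes by \cite{Ka}. The restriction of $\bar\rho$ to $\Gamma(p)$ is irreducible modulo $\ell$, so the first component vanishes too. Thus $h'$ is invariant under $\Gamma^0(p)$ and $T^4$, and has level one.

Now $h'_0\theta_1-h'_1\theta_0$, divided by $\eta^6$, is a holomorphic form of weight $-2$, and so it is zero. As $\theta_0$ and $\theta_1$ have no common zero, $h'$ is a constant multiple of $\theta$. Subtracting this multiple from $h$, we may assume that $Av=0$, where $v=h(\tau/p)$.

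The form $v$ transforms like $\theta(\tau/p)$. For the action of $\SL_2(\F_p)$, it is therefore an eigenvector of the lower triangular subgroup, with the Legendre symbol as its character. Let $A^-$ be the average over the lower unipotent subgroup. By the Bruhat decomposition, $A^-T^{4j}v$ is $(\frac jp)$ times a fixed vector for $j\neq0$. Hence $A^-Av=v/p$, and $h=0$.

The last assertion follows from Serre duality and base change.
\end{proof}

\section{An identity of Selberg zeta functions}\label{sec:selberg}

The goal of this section is to match the closed geodesics, weighted by the character of $\rho$, with their square roots in $\mathrm{GL}_2(\Z)$.

Call $\delta\in\mathrm{GL}_2(\Z)$ \emph{hyperbolic} if it has positive trace and a real eigenvalue $e^{l(\delta)/2}>1$. Let $l_0(\delta)$ be the translation length of a generator of its centralizer in $\mathrm{PSL}_2(\Z)$, and let $m(\delta)$ be its number of fixed points on $\mathbb P^1(\F_p)$. A hyperbolic $\gamma\in\SL_2(\Z)$ lies on a unique one-parameter subgroup of $\SL_2(\R)$, which determines a lift $\tilde\gamma\in\mathrm{Mp}_2(\Z)$. For large $s$, put
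\begin{align*}
\log Z_\rho(s)&=-\sum_{\gamma\in\SL_2(\Z)}m(\gamma)\tr\rho(\tilde\gamma)\,\frac{l_0(\gamma)}{l(\gamma)}\,\frac{e^{-sl(\gamma)}}{1-e^{-l(\gamma)}},\\
\log Z_e(s)&=-\frac12\sum_{\delta\in\mathrm{GL}_2(\Z)}m(\delta)\,\frac{l_0(\delta)}{l(\delta)}\,\frac{e^{-sl(\delta)}}{1-\det(\delta)e^{-l(\delta)}} .
\end{align*}
Both sums run over hyperbolic elements modulo conjugation by $\SL_2(\Z)$. These are the Selberg zeta functions of $\Gamma_0(p)$ for forms of type $\rho$ and for $\iota$-invariant functions.

\begin{theorem}\label{thm:zeta}
We have $Z_\rho(s)=Z_e(2s-\frac12)$.
\end{theorem}

\subsection{The character of $\rho$}
The map $\gamma\mapsto Q_\gamma$, where $Q_\gamma(y)=\det(y,\gamma y)$, identifies the conjugacy classes of trace $t$ with the classes of integral binary forms of discriminant $t^2-4$. Write $\Av$ for the average of a periodic function. The following formula is a case of the one in \cite{SZ}.

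\begin{lemma}\label{lem:character}
Up to replacing $\rho$ by $\bar\rho$, for $\gamma$ of trace $t>2$ and for both signs $\epsilon=\pm1$,
\[
\tr\rho(\tilde\gamma)=\sqrt{t+2\epsilon}\ \Av_{y\in\Z^2}\ e\Big(\frac{Q_\gamma(y)}{t+2\epsilon}\Big).
\]
This number lies in $\Q(i)$.
\end{lemma}

\begin{proof}
Consider the locally square-integrable functions on $\R^2$ with $F(x+y)=e(\det(y,x))F(x)$ for $y\in\Z^2$. As a representation of the Heisenberg group, their space is $L^2(\R)\otimes\C^2$. The element $\gamma$ acts by the tensor product of the Weil representation and $\rho$ (or $\bar\rho$). On $L^2(\R)$, the lift $\tilde\gamma$ is conjugate to a unitary dilation. The element $-1$ acts by the parity operator on $L^2(\R)$ and trivially on $\C^2$.

Compose $-\epsilon\gamma$ with an approximate identity on the Heisenberg group, and take the limit of the traces. On $L^2(\R)$ the limit is $(t+2\epsilon)^{-1/2}$. On the whole space it is $(t+2\epsilon)^{-1}$ times the sum of the multipliers at the $t+2\epsilon$ fixed points in $\R^2/\Z^2$. Writing these points as $(1+\epsilon\gamma)^{-1}y$ gives the formula.

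For the last claim, choose $\epsilon$ with $\ord_2(t+2\epsilon)\leq2$, and factor the average over the primes. If $\ell$ is odd and $\ell^a$ exactly divides $t+2\epsilon$, diagonalizing $Q_\gamma$ shows that the factor at $\ell$ is $\ell^{-a/2}$ times a fourth root of unity. If $\ord_2(t+2\epsilon)=2$, the factor at $2$ lies in $\Q(i)$. If $\ord_2(t+2\epsilon)=1$, then $Q_\gamma$ is a non-zero linear function modulo $2$, and this factor vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:zeta}}
Fix $t>2$, and let
\[
A(t)=\sum_{\tr\gamma=t}m(\gamma)\tr\rho(\tilde\gamma)\,l_0(\gamma)/l(\gamma).
\]
The weight $m\,l_0/l$ is rational and depends only on the content of $Q_\gamma$. The average in Lemma~\ref{lem:character} depends only on the genus of $Q_\gamma$. The cyclotomic automorphism attached to $a\in\hat\Z^\times$ acts on it by replacing $Q_\gamma$ with $aQ_\gamma$. If this automorphism fixes $\sqrt{t^2-4}$, scaling by $a$ permutes the genera of given discriminant and content, and these genera all contain the same number of classes. Hence
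\[
A(t)\in\big(\Q\sqrt{t-2}+\Q\sqrt{t+2}\big)\cap\Q(i).
\]
So $A(t)$ is rational, and it vanishes unless $t+2\epsilon=n^2$ for a sign $\epsilon$ and an integer $n>0$. The pair $(n,\epsilon)$ is then unique. We claim that in this case
\begin{equation}\label{eq:classes}
\sum_{\tr\gamma=t}m(\gamma)\tr\rho(\tilde\gamma)\,l_0(\gamma)=n\sum_{\substack{\tr\delta=n\\ \det\delta=\epsilon}}m(\delta)\,l_0(\delta).
\end{equation}
This implies the theorem. Indeed, with $l=l(\delta)$ we have $l(\gamma)=2l$ and $n=e^{l/2}+\epsilon e^{-l/2}$, so that
\[
n\,\frac{e^{-2sl}}{1-e^{-2l}}=\frac{e^{-(2s-1/2)l}}{1-\epsilon e^{-l}} .
\]

To prove \eqref{eq:classes}, put $d=n^2-4\epsilon$. The left side is a sum over the forms $Q$ of discriminant $n^2d$. The right side is a sum over those divisible by $n$, through $Q=nQ_\delta$. Since $A(t)$ is rational, we may replace $\tr\rho(\tilde\gamma)$ by its Galois average
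\[
n\prod_\ell\mu_\ell(Q),\qquad\mu_\ell(Q)=\Av_{a\in\Z_\ell^\times,\ y\in\Z_\ell^2}\ e\big(aQ(y)/\ell^{2v}\big),\qquad v=\ord_\ell(n).
\]
Let $\chi$ be the character of $\Q(\sqrt d)$. The sum of $l_0$ over the primitive classes of conductor $c$ is a constant times $c\prod_{\ell\mid c}(1-\chi(\ell)/\ell)$. So both sides of \eqref{eq:classes} factor over the primes $\ell$, and their factors agree when $\ell\nmid n$.

Let $\ell\mid n$, and abbreviate $\chi(\ell)$ to $\chi$. Write $\ell^{v-j}$ for the $\ell$-part of the content of $Q$, and $h_j$ for the $\ell$-factor of the corresponding class number. The forms divisible by $n$ at $\ell$ are those with $j\leq0$. For $\ell\neq p$ we must show that
\begin{equation}\label{eq:local}
\sum_{j\leq v}h_j\,\mu_\ell=\sum_{j\leq0}h_j .
\end{equation}

\begin{itemize}
\item Let $\ell$ be odd. Then $\chi=\pm1$ and $0\leq j\leq v$, with $h_0=1$ and $h_j=\ell^{j-1}(\ell-\chi)$ for $j>0$. Up to a unit, $Q$ is equivalent to $\ell^{v-j}(x^2-\ell^{2j}dy^2)$. Evaluating two Gauss sums gives $\mu_\ell=\ell^{-v}\chi^{v-j}$. The sum $\sum_jh_j\chi^{v-j}$ telescopes to $\ell^v$, which proves \eqref{eq:local}.

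\item Let $\ell=p$. We must now also include $m(\gamma)$, which is $p+1$ for $j<v$ and $1$ for $j=v$. The left side becomes
\[
p^{-v}\big((p+1)\chi p^{v-1}+p^{v-1}(p-\chi)\big)=1+\chi=m(\delta).
\]

\item Let $\ell=2$ and $v=1$. Then $8\mid d$. We find $\mu_2=1$ for $j<0$, $\mu_2=0$ for $j=0$, and $\mu_2=\frac12$ for $j=1$. Since $h_1=2h_0$, this gives \eqref{eq:local}.

\item Let $\ell=2$ and $v\geq2$. Put $u=d/4$, so that $u\equiv-\epsilon\bmod4$. For $j\geq0$, the form $Q$ is equivalent, up to a unit, to $2^{v-j}(x^2-4^juy^2)$. The average of $e(ax^2/2^r)$ over $x$ is $0$ for $r=1$, and is $2^{-r/2}(1+i^a)(\frac2a)^r$ for $r\geq2$. Hence $\mu_2=2^{-v}$ for $j=v$, which contributes $h_0$, and $\mu_2=0$ for $j=v-1$.

If $\epsilon=1$, then $j\geq0$, and $\mu_2=0$ for all $j\leq v-2$. If $\epsilon=-1$, then $j\geq-1$, and $\mu_2=2^{1-v}\chi^{v-j}$ for all $j\leq v-2$. For $j=-1$ this is the Gauss average modulo $2^{v-1}$ of a form of odd discriminant. These terms telescope to $h_{-1}$, as in the odd case. Thus \eqref{eq:local} holds for both signs. \qed
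\end{itemize}

\section{Determinants of Laplacians}\label{sec:det}

In this section we convert Theorem~\ref{thm:zeta} into a relation between determinants on the compact surface $X(\C)$. From now on the prime $p$ varies.

\subsection{Local quantities}
Let $\nu_2,\nu_3\in\{0,2\}$ be the numbers of elliptic points of $\Gamma_0(p)$ of orders $2$ and $3$.

\begin{definition}
A function of $p$ is \emph{local} if it is a real linear combination of $1$, $p$, $\nu_2$ and $\nu_3$. A finitely supported family of integers $(b_p)$ is \emph{balanced} if $\sum b_pF(p)=0$ for every local $F$. We write $F\approx F'$ if, for every balanced family, $\sum b_p(F(p)-F'(p))$ is a rational linear combination of $\log2$, $\log3$, and the $\log p$ with $b_p\neq0$.
\end{definition}

For instance, the genus $g$ and the hyperbolic area are local.

Call the cusps and the elliptic points \emph{special points}. Let $U\subset X(\C)$ be the union of the cusp neighborhoods $\mathrm{Im}(\tau)>2$ and $\mathrm{Im}(-1/p\tau)>2$ and of the discs of radius $1/10$ around the elliptic points. Put $M=X(\C)-U$ and $\Sigma=\partial M$, and let $C$ be the collar of $\Sigma$ in $M$ of width $1/10$.

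The isometry class of a component of $U\cup C$, together with the Hermitian bundle $\cS$ on it, is called its \emph{type}. There is one type for each order of elliptic point. The type of a cusp depends only on its width modulo $4$. So the number of components of each type is local. The involution $\iota$ acts by the standard reflection at both cusps, and exchanges the elliptic points in pairs. Its fixed locus is the image of the lines $\mathrm{Re}(\tau)=0$ and $\mathrm{Re}(\tau)=\frac12$. The length of this locus inside $M$ is
\[
\Lambda=\log4p+\log16p\approx0 .
\]

For each type, fix smooth metrics on the disc and on the bundle over it that agree with the hyperbolic and Petersson metrics near the boundary. Choose them so that the resulting smooth metric on $X(\C)$ is $\iota$-invariant. A tilde will indicate that an object is formed with the smooth metrics.

\subsection{Gluing}
We treat two Laplacians $\Delta$ simultaneously.
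\begin{enumerate}
\item[(I)] The operator $\bar\partial^*\bar\partial$ on $\cS$, normalized as the Maass Laplacian of weight $3/2$ minus $3/16$. Here $\lambda=(s-\frac14)(s-\frac34)$.
\item[(II)] The Laplacian on $\iota$-invariant functions. Here $\lambda=s(s-1)$.
\end{enumerate}
Write $\Delta_M$ and $\Delta_U$ for the operators on $M$ and $U$ with Dirichlet conditions along $\Sigma$. In weight $k$, the essential spectrum of $\bar\partial^*\bar\partial$ on a cusp is contained in $[(k-1)^2/4,\infty)$, and $0$ is not a Dirichlet eigenvalue. So $\Delta_U$ has a positive lower bound. The same holds for the bundle $\cM$.

For a section $f$ on $\Sigma$ and $\lambda\geq0$, let $q_M(f)$ be the minimum of $\|\bar\partial u\|^2+\lambda\|u\|^2$ over the extensions $u$ of $f$ to $M$. In case (II), use the Dirichlet integral in place of $\|\bar\partial u\|^2$. Define $q_U$ in the same way. Define $q_C$ using the extensions to $C$ that vanish on its other boundary.

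The forms $q_M+q_U$ and $q_C+q_U$ define Dirichlet-to-Neumann operators $N(\lambda)$ and $N_0(\lambda)$, which are elliptic of order one on $\Sigma$. The operator $N_0(\lambda)$ is invertible for all $\lambda\geq0$. The difference $N-N_0$ is smoothing, and it is $O(\lambda^{-\infty})$ in trace norm as $\lambda\to\infty$. Put
\[
D(\lambda)=\det(\Delta_M+\lambda)\cdot\det\big(N(\lambda)N_0(\lambda)^{-1}\big).
\]
The first determinant is zeta-regularized and the second is a Fredholm determinant. The function $D$ is positive and analytic for $\lambda>0$.

\begin{lemma}\label{lem:gluing}
Let $(b_p)$ be balanced. For large $\lambda$,
\begin{align*}
\sum b_p\log D^{\rm I}(\lambda)&=\sum b_p\log Z_\rho(s),\\
\sum b_p\log D^{\rm II}(\lambda)&=\sum b_p\big(\log Z_e(s)+\tfrac14(s-\tfrac12)\Lambda\big).
\end{align*}
In both cases, $\sum b_p\log\tilde D(\lambda)=\sum b_p\log\det(\tilde\Delta+\lambda)$ for all $\lambda>0$.
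\end{lemma}

\begin{proof}
Let $\Pi$ be the operator that sends $f$ to its minimizing extension to $M\cup U$. Then $dN/d\lambda=\Pi^*\Pi$, and Krein's formula reads
\[
(\Delta+\lambda)^{-1}-(\Delta_M\oplus\Delta_U+\lambda)^{-1}=\Pi N^{-1}\Pi^* .
\]
This operator is of trace class, with trace $\Tr(N^{-1}dN/d\lambda)$. The corresponding trace for $N_0$ is local. Differentiating once more gives
\[
-\frac{d^2}{d\lambda^2}\log D(\lambda)=\Tr\big((\Delta+\lambda)^{-2}-(\Delta_U+\lambda)^{-2}\big)+(\text{local}).
\]

For the smooth metrics, the right side is $-\frac{d^2}{d\lambda^2}\log\det(\tilde\Delta+\lambda)$ plus a local term.

For the hyperbolic metric, compute the trace by integrating the kernels over the surface truncated at height $Y$ in each cusp, and let $Y\to\infty$. The kernel of $(\Delta+\lambda)^{-2}$ is a sum over $\Gamma_0(p)$, extended by $\iota$ in case (II). It unfolds as in the proof of the Selberg trace formula \cite[Chapters 9--10]{He}, with the following contributions.
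\begin{itemize}
\item The hyperbolic classes give $-\frac{d^2}{d\lambda^2}\log Z_\rho$ in case (I), and $-\frac{d^2}{d\lambda^2}\log Z_e$ in case (II).
\item The identity and the elliptic classes give local terms.
\item At each cusp, the parabolic classes and the kernel of $(\Delta_U+\lambda)^{-2}$ give terms that depend, up to $o(1)$, only on $Y$ and on the type of the cusp. At an elliptic point, this kernel also depends only on the type.
\item In case (II) there are two classes of reflections, whose axes join the cusps. Their contribution per unit length is that of a glide reflection with $l=0$. They give $-\frac{d^2}{d\lambda^2}\frac14(s-\frac12)\Lambda$, plus terms from the four ends that are independent of $p$ up to $o(1)$.
\end{itemize}

In each of the claimed identities, the two sides therefore differ by a polynomial in $\lambda$ of degree at most one. To see that it vanishes, let $\lambda\to\infty$. The Fredholm determinants and the zeta functions tend to $1$. The asymptotic expansions of $\log\det(\Delta_M+\lambda)$ and $\log\det(\tilde\Delta+\lambda)$ are determined by the heat coefficients. These are local, apart from the multiples of $\Lambda$ that the fixed curves of $\iota$ contribute in case (II). The latter accompany only odd powers of $\sqrt\lambda$. The same is true of the expansion of $s-\frac12=\sqrt{\lambda+1/4}$. So no linear or constant term survives in a balanced sum.
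\end{proof}

\subsection{Passage to smooth metrics}
Let $G_0$ be the Gram determinant of an $R$-basis of $S=H^0(\cS)$, and let $G_1$ be the squared norm of $\theta\in H^0(\cM)$. Let $\vol$ be the area of $X(\C)$.

\begin{lemma}\label{lem:limit}
Up to local terms, the limit of $\log(D(\lambda)/\tilde D(\lambda))$ as $\lambda\to0$ equals $\log(G_0G_1/\tilde G_0\tilde G_1)$ in case {\rm(I)}, and $\log(\vol/\widetilde{\vol})$ in case {\rm(II)}.
\end{lemma}

\begin{proof}
The two metrics agree on a neighborhood of $M$. So $N-\tilde N$ is smoothing, and
\[
D/\tilde D=\det(N\tilde N^{-1})\big/\det(N_0\tilde N_0^{-1}).
\]
The logarithm of the denominator is local, and is continuous at $\lambda=0$.

Consider case (I), and let $W$ be the Sobolev space $H^{1/2}(\Sigma,\cS)$. At $\lambda=0$, the kernels $W_M$ and $W_U$ of $q_M$ and $q_U$ consist of the boundary values of square-integrable holomorphic sections. For either metric, these are the sections that are regular at the special points as sections of $\cS$. Indeed, in weight $3/2$ square-integrability at a cusp amounts to cuspidality. So $W_U$ is the same for both metrics, and $N(0)$ and $\tilde N(0)$ have the same kernel $H^0(\cS)$. On this kernel, $dN/d\lambda$ is the $L^2$ inner product. Hence
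\[
\lim_{\lambda\to0}\det(N\tilde N^{-1})=(G_0/\tilde G_0)\cdot r,
\]
where $r$ is the determinant of the form $q_M+q_U$ relative to $q_M+\tilde q_U$ on $W/H^0(\cS)$, at $\lambda=0$.

Now use the Mayer--Vietoris sequence
\[
0\longrightarrow W/H^0(\cS)\longrightarrow W/W_M\oplus W/W_U\longrightarrow H^1(\cS)\longrightarrow0 .
\]
The middle term carries the two Hilbert norms $q_M\oplus q_U$ and $q_M\oplus\tilde q_U$. Their relative determinant is that of $q_U$ and $\tilde q_U$, so its logarithm is local. It is also the product of $r$ and of the relative determinant of the two quotient norms on $H^1(\cS)$.

The operator $\bar\partial$ maps onto the square-integrable $(0,1)$-forms on each of $M$ and $U$, because the Dirichlet Laplacian of $\cM$ has a positive lower bound there. So the quotient norm of a class is the least $L^2$ norm of a Dolbeault representative. This is dual to the $L^2$ norm on the square-integrable holomorphic forms of weight $1/2$, which for either metric are the sections of $\cM$. The relative determinant on $H^1(\cS)$ is thus $\tilde G_1/G_1$. This settles case (I).

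In case (II) the Dirichlet integral is conformally invariant, so $N(0)=\tilde N(0)$. The kernel consists of the constants, and the limit is $\vol/\widetilde{\vol}$.
\end{proof}

Write $\det'$ for the regularized product of the non-zero eigenvalues.

\begin{proposition}\label{prop:comparison}
We have
\[
\log V(S)+\log\frac{\det'\tilde\Delta^{\rm I}}{\tilde G_0\tilde G_1}\ \approx\ \log\frac{\det'\tilde\Delta^{\rm II}}{\widetilde{\vol}} .
\]
\end{proposition}

\begin{proof}
The substitution $s\mapsto2s-\frac12$ turns the parameter $\lambda$ of case (I) into the parameter $4\lambda$ of case (II). By Theorem~\ref{thm:zeta} and Lemma~\ref{lem:gluing}, every balanced family satisfies
\[
\sum b_p\log D^{\rm I}(\lambda)=\sum b_p\Big(\log D^{\rm II}(4\lambda)-\tfrac14\Lambda\sqrt{4\lambda+1/4}\Big).
\]
This holds for large $\lambda$, and hence for all $\lambda>0$. Let $\lambda\to0$, and apply Lemma~\ref{lem:limit} and the last part of Lemma~\ref{lem:gluing}. The dimensions $g$ and $1$ of the kernels are local, so the multiples of $\log\lambda$ cancel. We obtain
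\[
\log(G_0G_1)+\log\frac{\det'\tilde\Delta^{\rm I}}{\tilde G_0\tilde G_1}\ \approx\ \log\vol+\log\frac{\det'\tilde\Delta^{\rm II}}{\widetilde{\vol}}-\frac\Lambda8 .
\]
Since $\theta$ has level one, $G_1/\vol$ is independent of $p$. Finally, $\log G_0-\log V(S)$ is a constant multiple of $g$, and $\Lambda\approx0$.
\end{proof}

\section{The arithmetic Riemann--Roch theorem}\label{sec:RR}

We now evaluate the two determinants in Proposition~\ref{prop:comparison}. All metrics are the smooth ones unless stated otherwise. Arithmetic degrees over $R$, or over a finite extension of $R$, are normalized by the degree of the extension. They are defined modulo rational combinations of $\log2$, $\log3$ and $\log p$.

\subsection{Characteristic numbers}

\begin{lemma}\label{lem:chern}
The arithmetic degrees of $\hat c_1(K)^2$, $\hat c_1(\cS)\hat c_1(K)$ and $\widehat{\mathrm{ch}}_2(\cS)$ are all $\approx0$.
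\end{lemma}

\begin{proof}
We compute on the cover $X'=X(24p)$, over a finite extension of $R$, and divide by its degree over $X$. Let $U'$ be the preimage of $U$. The points of $X'$ above special points extend to disjoint sections. Away from these sections, the pullback of $\cS$ has the basis $\eta^3e_0,\eta^3e_1$, where $e_0,e_1$ is the standard basis of $\C^2$. Outside $U'$, this basis is orthogonal and both vectors have the Petersson norm of $\eta^3$. Near one of the sections, the pullback of $\cS$ is obtained by multiplying the two eigenlines of the local monodromy of $\rho$ by powers of a local parameter.

The projective image of $\rho$ is the octahedral group. The coordinates of $e_0$ in any of these unitary eigenbases therefore have squared absolute value $(1+c)/2$, with $c\in\{0,\pm1,\pm1/\sqrt2,\pm1/\sqrt3\}$. Each is zero or a unit away from $6$. So the saturation $L$ of $\eta^3e_0$ is a subbundle, and the quotient $L'$ is a line bundle. With the induced metrics, $\widehat{\mathrm{ch}}_2(\cS)$ is the sum of $\frac12\hat c_1(L)^2+\frac12\hat c_1(L')^2$ and a Bott--Chern term. The latter is supported on $U'$, since the extension splits holomorphically and orthogonally elsewhere.

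Let $\hat\omega$ be the class of the Hodge bundle with its Petersson metric, in the intersection theory of \cite{Ku}. The sections $\eta^3e_0$, $\eta^3e_1$ and $\eta^4\,dq/q$ show that the class of each of $L$, $L'$ and $K$ has the form
\[
a\,\hat\omega+\sum_P\xi_P,\qquad a\in\{\tfrac32,2\},
\]
up to a fixed rescaling of the metric, whose effect is local. Here $P$ runs over the points above special points, and $\xi_P$ is a rational multiple of $P$ with a Green function supported in the component of $U'$ around $P$.

The number $\hat\omega^2$ contributes a constant times $p+1$, and $\xi_P\xi_Q=0$ for $P\neq Q$. Each of $\hat\omega\xi_P$ and $\xi_P^2$ is an integral over the component around $P$, plus multiples of the degrees of the Hodge bundle and of the conormal bundle along $P$. At a cusp, these two lines are trivialized over the base by the differential and the parameter of the Tate curve. The width of the cusp changes their norms only by powers of $p$. At an elliptic point, they are pulled back from level one.

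Finally, $\Gamma_0(p)$ has the same projective image under $\rho$ as $\SL_2(\Z)$. So the eigenbases at the points above a given special point of $X$ are equidistributed over an orbit of the octahedral group. The total contribution of these points, including the Bott--Chern term and divided by the degree of the cover, thus depends only on the type of the special point.
\end{proof}

\begin{proposition}\label{prop:RR}
We have
\[
\log\frac{\det'\tilde\Delta^{\rm I}}{\tilde G_0\tilde G_1}\approx0,\qquad
\log\frac{\det'\tilde\Delta^{\rm II}}{\widetilde{\vol}}\approx\log\Omega(J).
\]
\end{proposition}

\begin{proof}
Let $E$ be a Hermitian bundle on $X_R$ with free cohomology. Let $G(E)$ be the product of the Gram determinants of bases of $H^0(E)$ and $H^0(K\otimes E^\vee)$, and let $\Delta_E=\bar\partial^*\bar\partial$. The arithmetic Riemann--Roch theorem \cite{De,GS} states that
\[
\frac12\log\frac{\det'\Delta_E}{G(E)}=\widehat{\deg}\Big(\widehat{\mathrm{ch}}_2(E)-\tfrac12\hat c_1(E)\hat c_1(K)+\tfrac{\mathrm{rk}\,E}{12}\hat c_1(K)^2\Big),
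\]
up to a universal linear combination of $(1-g)\,\mathrm{rk}\,E$, $h^0(E)$ and $h^1(E)$.

By Proposition~\ref{prop:torsion}, this applies to $E=\cS$, with $G(E)=\tilde G_0\tilde G_1$. Lemma~\ref{lem:chern} then gives the first formula.

Next take $E=\cO$. Let $\Omega^e$ and $\Omega^o$ be the absolute values of the determinants of the periods of a basis of $H^0(X_R,K)$ over bases of $H^e$ and $H^o$. Then $\Omega^e\sim\Omega(J)$. By the bilinear relations, the Gram determinant of the basis of $H^0(X_R,K)$ is $\sim\Omega^e\Omega^o$. Writing $\tilde\Delta^o$ for the Laplacian on odd functions, we obtain
\begin{equation}\label{eq:product}
\log\big({\det}'\tilde\Delta^{\rm II}\cdot\det\tilde\Delta^o\big)\approx\log\big(\widetilde{\vol}\cdot\Omega^e\Omega^o\big).
\end{equation}

The quotient of these two determinants is the analytic torsion of the $\iota$-invariant de Rham complex. Indeed, the Hodge star identifies invariant $2$-forms with odd functions. By the equivariant Cheeger--M\"uller theorem \cite{BZ}, this torsion agrees with the Reidemeister torsion up to a rational power of $2$. Since the cohomology of $X(\C)$ is torsion-free, this means that, up to such a power,
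\[
{\det}'\tilde\Delta^{\rm II}\big/\det\tilde\Delta^o=\widetilde{\vol}\big/G^e,
\]
where $G^e$ is the Gram determinant of the harmonic forms in a basis of $H^1(X(\C),\Z)^{\iota}$. The real parts of our basis of $H^0(X_R,K)$ are $\iota$-invariant. They have period determinant $\Omega^e$ and Gram determinant $\sim\Omega^e\Omega^o$. Hence $G^e\sim\Omega^o/\Omega^e$. Combining this with \eqref{eq:product} gives the second formula.
\end{proof}

Propositions~\ref{prop:comparison} and~\ref{prop:RR} together give the following.

\begin{corollary}\label{cor:local}
We have $\log V(S)\approx\log\Omega(J)$.
\end{corollary}

\section{Small levels and a numerical example}\label{sec:small}

We conclude by determining the remaining local term from six values of $p$. Put $u(p)=\Omega(J)/V(S)$. By Proposition~\ref{prop:divisibility}, it is a positive element of $\Z[1/6p]$.

\subsection{Curves of genus at most one}

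\begin{lemma}\label{lem:small}
We have $u(p)\sim1$ for $p=5,7,11,13,17,19$.
\end{lemma}

\begin{proof}
For $p=5,7,13$ the genus is zero, and there is nothing to prove. For $p=11,17,19$, the variety $J=J^-$ is an elliptic curve, and $L(J,1)/\Omega(J)$ equals $\frac15$, $\frac14$ and $\frac13$ respectively \cite{Cr}. So $(p-1)L(J,1)\sim\Omega(J)$.

In each of these three characteristics there are two supersingular curves. For $p=11$ and $17$ exactly one of them has an automorphism of order $3$, and for $p=19$ exactly one has an automorphism of order $4$. The coefficient of $q^3$, respectively $q^4$, in $\vartheta_1-\vartheta_2$ is therefore a unit of $R$, and $\Theta=S$. Proposition~\ref{prop:reduction} now gives $V(S)\sim\Omega(J)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:period}]
Fix $p$ and a prime $\ell\nmid6p$. The invariants of the six small levels are
\[
\begin{array}{c|cccccc}
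p&5&7&11&13&17&19\\ \hline
\nu_2&2&0&0&2&2&0\\
\nu_3&0&2&0&2&0&2
\end{array}
\]
For each of the sets
\[
\{7,11,13,19\},\qquad\{5,11,13,17\},\qquad\{5,7,13,17\},\qquad\{5,7,11,17\},
\]
the four vectors $(1,p,\nu_2,\nu_3)$ are linearly independent. At least one of these sets does not contain $\ell$. If $p$ belongs to it, then $\ord_\ell u(p)=0$ by Lemma~\ref{lem:small}.

Otherwise there is a balanced family, supported on this set and on $p$, with $b_p\neq0$. By Corollary~\ref{cor:local} and Lemma~\ref{lem:small}, the number $\log u(p)$ is then a rational combination of logarithms of primes different from $\ell$. So again $\ord_\ell u(p)=0$.

Hence $u(p)\in R^\times$. Up to a unit, $u(p)$ is the product of the two elements $\Omega(J^\pm)/V(S^\pm)$ of $R$. Both are therefore units.
\end{proof}

By Proposition~\ref{prop:reduction}, this also proves Theorems~\ref{thm:heegner} and~\ref{thm:theta}.

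\begin{proof}[Proof of Corollary~\ref{cor:curve}]
Let $f$ be the newform of $E$, and choose $\gamma$ as in the proof of Proposition~\ref{prop:divisibility}. By Theorem~\ref{thm:period}, the form $B_\gamma$ is perfect over $\Z_{(\ell)}$. Since $\ell$ does not divide the modular degree, the idempotent of $f$ preserves the free module $H^e\otimes\Z_{(\ell)}$, and so it lies in $\T\otimes\Z_{(\ell)}$. The $f$-component of $B_\gamma$ is therefore perfect as well.

Scale $g_f$ to be a primitive element of $S$. The Manin constant of $E$ is prime to $\ell$, so we have shown that $\Omega(E)/\pi\langle g_f,g_f\rangle$ is a rational $\ell$-adic unit. By \eqref{eq:gkz}, a generator of $\cH_E\otimes\Z_{(\ell)}$ then has height $L'(E,1)/\Omega(E)$, up to such a unit. The Tamagawa number of $E$ is at most $2$, because the reduction at $p$ is non-split. The torsion of $E(\Q)$ has order prime to $\ell$, by the description of $J(\Q)_{\rm tors}$ recalled in the introduction. The corollary follows.
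\end{proof}

\subsection{The level $37$}
The first prime for which $J^+$ is non-zero is $p=37$, a level that plays no part in Lemma~\ref{lem:small}. Here $X^+$ is the elliptic curve $y^2+y=x^3-x$. Its Mordell--Weil group is generated by $(0,0)$, and the tables of \cite{Za} show that the Heegner divisors span it. One has
\[
L'(J^+,1)=0.30599\ldots,\qquad\Omega(J^+)=5.98691\ldots,\qquad\Reg(\cH)=0.05111\ldots
\]
The first number is the product of the other two, in agreement with Theorem~\ref{thm:heegner}.

\begin{thebibliography}{BDGR}

\bibitem[BDGR]{BDGR} L.~Beneish, H.~Darmon, L.~Gehrmann and M.~Roset, \emph{The Gross--Kohnen--Zagier theorem via $p$-adic uniformization}, arXiv preprint, 2024.

\bibitem[BZ]{BZ} J.-M.~Bismut and W.~Zhang, \emph{Milnor and Ray--Singer metrics on the equivariant determinant of a flat vector bundle}, Geom. Funct. Anal. 4 (1994).

\bibitem[Bo1]{Bo1} R.~Borcherds, \emph{Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).

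\bibitem[Bo2]{Bo2} R.~Borcherds, \emph{The Gross--Kohnen--Zagier theorem in higher dimensions}, Duke Math. J. 97 (1999); correction, ibid. 105 (2000).

\bibitem[BO]{BO} J.~Bruinier and K.~Ono, \emph{Heegner divisors, $L$-functions and harmonic weak Maass forms}, Ann. of Math. 172 (2010).

\bibitem[BFK]{BFK} D.~Burghelea, L.~Friedlander and T.~Kappeler, \emph{Meyer--Vietoris type formula for determinants of elliptic differential operators}, J. Funct. Anal. 107 (1992).

\bibitem[CV]{CV} F.~Calegari and A.~Venkatesh, \emph{A torsion Jacquet--Langlands correspondence}, Ast\'erisque 409 (2019).

\bibitem[Cr]{Cr} J.~Cremona, \emph{Algorithms for modular elliptic curves}, 2nd ed., Cambridge University Press, 1997.

\bibitem[De]{De} P.~Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem[EZ]{EZ} M.~Eichler and D.~Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.

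\bibitem[Fi]{Fi} S.~Finski, \emph{Analytic torsion for surfaces with cusps I}, Comm. Math. Phys. 378 (2020).

\bibitem[Fr]{Fr} G.~Freixas i Montplet, \emph{The Jacquet--Langlands correspondence and the arithmetic Riemann--Roch theorem for pointed curves}, Int. J. Number Theory 8 (2012).

\bibitem[GS]{GS} H.~Gillet and C.~Soul\'e, \emph{An arithmetic Riemann--Roch theorem}, Invent. Math. 110 (1992).

\bibitem[Gr]{Gr} B.~Gross, \emph{Heights and the special values of $L$-series}, CMS Conf. Proc. 7 (1987).

\bibitem[GKZ]{GKZ} B.~Gross, W.~Kohnen and D.~Zagier, \emph{Heegner points and derivatives of $L$-series II}, Math. Ann. 278 (1987).

\bibitem[He]{He} D.~Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol. 2}, Lecture Notes in Math. 1001, 1983.

\bibitem[KS]{KS} S.~Katok and P.~Sarnak, \emph{Heegner points, cycles and Maass forms}, Israel J. Math. 84 (1993).

\bibitem[Ka]{Ka} N.~Katz, \emph{A result on modular forms in characteristic $p$}, Lecture Notes in Math. 601, 1977.

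\bibitem[Ko1]{Ko1} W.~Kohnen, \emph{Newforms of half-integral weight}, J. Reine Angew. Math. 333 (1982).

\bibitem[Ko2]{Ko2} W.~Kohnen, \emph{Fourier coefficients of modular forms of half-integral weight}, Math. Ann. 271 (1985).

\bibitem[KZ]{KZ} W.~Kohnen and D.~Zagier, \emph{Values of $L$-series of modular forms at the center of the critical strip}, Invent. Math. 64 (1981).

\bibitem[KL]{KL} V.~Kolyvagin and D.~Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Leningrad Math. J. 1 (1990).

\bibitem[Ku]{Ku} U.~K\"uhn, \emph{Generalized arithmetic intersection numbers}, J. Reine Angew. Math. 534 (2001).

\bibitem[Ma]{Ma} B.~Mazur, \emph{Modular curves and the Eisenstein ideal}, Publ. Math. IH\'ES 47 (1977).

\bibitem[McG]{McG} W.~McGraw, \emph{The rationality of vector valued modular forms associated with the Weil representation}, Math. Ann. 326 (2003).

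\bibitem[OS]{OS} K.~Ono and C.~Skinner, \emph{Fourier coefficients of half-integral weight modular forms modulo $\ell$}, Ann. of Math. 147 (1998).

\bibitem[Pr1]{Pr1} K.~Prasanna, \emph{Arithmetic properties of the Shimura--Shintani--Waldspurger correspondence}, Invent. Math. 176 (2009).

\bibitem[Pr2]{Pr2} K.~Prasanna, \emph{On $p$-adic properties of central $L$-values of quadratic twists of an elliptic curve}, Canad. J. Math. 62 (2010).

\bibitem[Sh]{Sh} G.~Shimura, \emph{The periods of certain automorphic forms of arithmetic type}, J. Fac. Sci. Univ. Tokyo 28 (1982).

\bibitem[SZ]{SZ} N.-P.~Skoruppa and D.~Zagier, \emph{A trace formula for Jacobi forms}, J. Reine Angew. Math. 393 (1989).

\bibitem[Wa]{Wa} J.-L.~Waldspurger, \emph{Correspondances de Shimura et quaternions}, Forum Math. 3 (1991).

\bibitem[YZZ]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. 145 (2009).

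\bibitem[Za]{Za} D.~Zagier, \emph{Modular points, modular curves, modular surfaces and modular forms}, Lecture Notes in Math. 1111, 1985.

\end{thebibliography}

\end{document}
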